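\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\NRD}{NRD}
\DeclareMathOperator{\CL}{CL}
\DeclareMathOperator{\SPR}{SPR}
\DeclareMathOperator{\pdisc}{pdisc}
\DeclareMathOperator{\supp}{supp}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Random unions and optimal code sparsification}
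\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every code $\calC\subseteq\{0,1\}^n$ of non-redundancy $k$ has an $\eps$-sparsifier with $O(k\eps^{-2}\log(1+\eps^2n/k))$ coordinates, and that this is optimal up to an absolute constant whenever $k\ge\log(1/\eps)$. This removes all the lower-order factors from the bound of Lovett, Meka and Wang, and closes the factor $1/\eps$ left by their lower bound. For smaller $k$ we prove a stronger upper bound, which is matched by codes of non-redundancy $k+1$.

For weighted codes of chain length $\ell$, we determine the optimal size to be $\Theta(\ell\eps^{-2+2/\ell})$ for all $\ell$ and $\eps$. In particular, hypergraph cuts and linear codes over any field have sparsifiers of linear size. The main tool converts additive discrepancy bounds for the union closure of a family into multiplicative bounds for the family itself.
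\end{abstract}

\section{Introduction}

Sparsification asks how many terms of a nonnegative sum must be kept, after reweighting, to preserve its value on every input. The model case is graph cuts. Bencz\'ur and Karger \cite{BK96} showed by sampling that $O(N\log N/\eps^2)$ edges preserve all cuts of an $N$-vertex graph up to a factor $1\pm\eps$. Batson, Spielman and Srivastava \cite{BSS12} later reached $O(N/\eps^2)$ using linear algebra.

Khanna, Putterman and Sudan \cite{KPS24} extended near-linear sparsification to linear codes, and Brakensiek and Guruswami \cite{BG25} extended it to arbitrary codes. These arguments rely on sampling and lose logarithmic factors. Recently, Reis and Rothvoss \cite{RR26} obtained linear-size $\ell_1$ sparsifiers by a volume argument. Basu, Kothari, Meka and Tudose \cite{BKMT26} combined it with the symmetry of characters to obtain sparsifiers of size $O(k/\eps^2)$ for binary linear codes of dimension $k$. A general code has no such algebraic structure, which leads to the following question:
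\begin{center}
\emph{What is the optimal size of a sparsifier for an arbitrary code, up to a constant factor?}
\end{center}

\subsection{Code sparsification}

Let $\calC\subseteq\{0,1\}^n$, and let $w\in\R_{\ge0}^n$ be a vector of weights. A vector $\alpha\in\R^n_{\ge0}$ is an \emph{$\eps$-sparsifier} of $(\calC,w)$ if
\[
|\ip{\alpha}{c}-\ip{w}{c}|\le\eps\ip{w}{c}\qquad\text{for all }c\in\calC.
\]
Its \emph{size} is $|\supp(\alpha)|$. When no weights are mentioned, $w$ is the all-ones vector. Throughout, $\eps\in(0,1/4)$.

A \emph{$k$-moonflower} \cite{LMW26} consists of $k$ sets, each having an element that lies in none of the other $k-1$. The \emph{non-redundancy} $\NRD(\calC)$ is the largest $k$ for which the supports of some $k$ codewords form a moonflower. Write $\SPR(k,n,\eps)$ for the least $s$ such that every $\calC\subseteq\{0,1\}^n$ with $\NRD(\calC)\le k$ has an $\eps$-sparsifier of size at most $s$.

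The upper bound in \cite{BG25} is $O(k(\log n)^6/\eps^2)$. The best previous bounds are those of Lovett, Meka and Wang \cite{LMW26}, who proved, for large $n$,
\[
\Omega\Big(\frac{k\log(n/k)}{\eps}\Big)\ \le\ \SPR(k,n,\eps)\ \le\ \frac{k\log n}{\eps^2}\cdot\mathrm{poly}\big(\log(k/\eps),\log\log n\big).
\]
They expected $1/\eps^2$ to be the true dependence on the error, and they asked for an algorithm. Our bounds are expressed through the quantity
\[
M(k,\eps):=k\,\eps^{-2k/(k+1)}\ \le\ k/\eps^2 .
\]

\begin{theorem}[Code sparsification]\label{thm:main}
Let $k\ge1$ and $M=M(k,\eps)$. Every $\calC\subseteq\{0,1\}^n$ with $\NRD(\calC)\le k$ has an $\eps$-sparsifier of size
\[
O\Big(M\log\Big(1+\frac nM\Big)\Big)\ \le\ O\Big(\frac k{\eps^2}\log\Big(1+\frac{\eps^2n}{k}\Big)\Big).
\]
Given $k$, $\eps$ and the list of codewords, it can be found in randomized polynomial time.
\end{theorem}

We complement this with a lower bound of the same form, valid for all parameters.

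\begin{theorem}[Lower bound]\label{thm:lower}
Let $k,n\ge1$ and $M=M(k,\eps)$. There is a code $\calC\subseteq\{0,1\}^n$ with $\NRD(\calC)\le k+1$ all of whose $\eps$-sparsifiers have size $\Omega(M\log(1+n/M))$. If $k=1$, one can take $\NRD(\calC)=1$.
\end{theorem}

For $k\ge2$ we have $M(k,\eps)/M(k-1,\eps)\le2\eps^{-2/(k(k+1))}$, which is at most $8$ once $k^2\ge\log(1/\eps)$. Also, $M(k,\eps)\ge k/(4\eps^2)$ once $k\ge\log(1/\eps)$. The two theorems therefore give the following.

\begin{corollary}[Optimal size]\label{cor:tight}
If $k\ge\log(1/\eps)$, then for every $n$,
\[
\SPR(k,n,\eps)=\Theta\Big(\frac k{\eps^2}\log\Big(1+\frac{\eps^2n}{k}\Big)\Big).
\]
More generally, $\SPR(k,n,\eps)=\Theta(M\log(1+n/M))$ with $M=M(k,\eps)$ whenever $k\ge\sqrt{\log(1/\eps)}$ or $k=1$.
\end{corollary}

Thus the dependence $1/\eps^2$ is correct when $k=\Omega(\log(1/\eps))$, and it can be beaten when $k$ is smaller. In the range $2\le k=o(\sqrt{\log(1/\eps)})$ our bounds do not match: they differ by a factor $O(\eps^{-2/(k(k+1))})$.

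\subsection{Chain length}

For weighted codes the relevant parameter is the \emph{chain length} $\CL(\calC)$. It is the largest $\ell$ for which there are $\ell$ codewords, each of whose supports has an element lying in none of the \emph{earlier} ones. Improving on \cite{BG25}, Brakensiek, Guruswami and Putterman \cite{BGP26} obtained sparsifiers of size $\ell/\eps^2$ times polylogarithmic factors. Graph cuts give a lower bound of $\Omega(\ell/\eps^2)$ when $\ell$ is at least of order $1/\eps^2$ \cite{CKST19}. Here we find the answer in the whole range.

\begin{theorem}[Weighted sparsification]\label{thm:cl}
Let $\ell\ge1$. If $\CL(\calC)\le\ell$, then $(\calC,w)$ has an $\eps$-sparsifier of size $O(\ell\eps^{-2+2/\ell})$ for every $w$. Given $\ell$, $\eps$, $w$ and the list of codewords, it can be found in randomized polynomial time. Conversely, for every $\ell$ and $\eps$, some unweighted code with $\CL(\calC)\le\ell$ requires size $\Omega(\ell\eps^{-2+2/\ell})$.
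\end{theorem}

\begin{corollary}[Linear-size sparsifiers]\label{cor:linear}
The Hamming weights of a $k$-dimensional linear code over any field are preserved up to a factor $1\pm\eps$ by $O(k/\eps^2)$ weighted coordinates. The cuts of a weighted hypergraph on $N$ vertices are preserved up to a factor $1\pm\eps$ by $O(N/\eps^2)$ reweighted hyperedges.
\end{corollary}

The first statement extends the binary case proved in \cite{BKMT26}. The second improves the bound $O(N\log N/\eps^2)$ of Chen, Khanna and Nagda \cite{CKN20}.

The method also applies to codewords with nonnegative real entries. As an illustration we prove the following.

\begin{theorem}[$\ell_p$ sparsifiers]\label{thm:lp}
Let $0<p<2$ and $g_1,\ldots,g_n\in\R^d$. There is $\alpha\in\R_{\ge0}^n$ with $O_p(d/\eps^2)$ nonzero entries such that $\sum_i\alpha_i|\ip{g_i}{\xi}|^p\in(1\pm\eps)\sum_i|\ip{g_i}{\xi}|^p$ for all $\xi\in\R^d$.
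\end{theorem}

For $p=1$ this is the version of Schechtman's problem stated in \cite[Conjecture 2]{Rei26}, for which \cite{RR26} gives $O(d\eps^{-2}\log(1/\eps))$.

\subsection{Proof overview}

\paragraph{Relative discrepancy.} As in \cite{RR20,RR26,BKMT26}, we shrink the support by a constant factor at a time. For a family $\calF$ on $m$ points, one step needs a vector $x\in[-1,1]^m$ with many coordinates equal to $-1$ and with $|\sum_{i\in S}x_i|\le\delta|S|$ for all $S\in\calF$. VC theory controls only additive error, which says nothing about small sets. The difficulty is to make the error proportional to $|S|$.

We maximize a random linear function $\ip{\tau}{x}$, with $\tau\in\{\pm1\}^m$, over the polytope given by these constraints. This way of finding partial colorings is due to Eldan and Singh \cite{ES18}. Suppose few coordinates of the optimum are $\pm1$. Then duality gives $\tau=u-v$ on most coordinates, where $u$ and $v$ are nonnegative combinations of indicators of members of $\calF$, with typical entries $O(1/\delta)$.

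The key observation is that for any such $u$ and any $t>0$, the vector $(1-e^{-tu_i})_i$ is the expected indicator of a random union of members of $\calF$. Taking $t\approx\delta$, we see that differences of two such expectations reproduce most of the signs of $\tau$ with margin $\Omega(\delta)$. This cannot happen for most $\tau$ when $\delta\gg\sqrt{k/m}$, because the union closure has VC dimension at most $k$. The union closure and its VC dimension already appear in \cite{BG25}, where random unions are analyzed by the entropy method of Gilmer \cite{Gil22}. We use only their marginals.

\paragraph{Sparsification.} For Theorem \ref{thm:main} we group coordinates by their current weight and color each group separately. Only $O(\log(1+n/M))$ groups matter, and this is the sole source of the logarithm. For Theorem \ref{thm:cl} we instead sort the coordinates by weight and intersect every set with every prefix. Chain length turns out to control the union closure of this larger family.

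\paragraph{Lower bounds.} A second moment computation shows that a random linear code, over a field of suitable size, does reproduce most sign vectors with margin $\Omega(\eps)$. This yields a block of $\Omega(M)$ coordinates of which every sparsifier must keep half. We then stack logarithmically many such blocks without increasing the non-redundancy.

\subsection{Organization}
Section \ref{sec:prelim} collects definitions and standard tools. Section \ref{sec:relative} proves the relative discrepancy theorem. Section \ref{sec:upper} derives the upper bounds from it, and Section \ref{sec:lower} proves the lower bounds.

\subsection{Future directions}
\begin{enumerate}
\item \textbf{Constant non-redundancy.} For fixed $k\ge2$, the exponent of $1/\eps$ lies between $2-2/k$ and $2-2/(k+1)$. What is it? If a bipartite graph has no copy of $K_{k+1,k+1}$ minus a perfect matching, then the complements of the neighborhoods on one side have non-redundancy at most $k$. For $k=3$ the forbidden graph is the cube, so we expect the question to be related to its Tur\'an number.
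\item \textbf{Succinct inputs.} Our algorithms read all codewords, so for Corollary \ref{cor:linear} they take exponential time. Can those sparsifiers be found efficiently from a generator matrix or a list of hyperedges?
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and implied constants are absolute unless marked by a subscript. For a vector $x$ and a set $S$, write $x(S):=\sum_{i\in S}x_i$. We will use that $s\mapsto s\log(1+n/s)$ is increasing, is at most $n/\ln2$, and changes by at most a factor $C$ when $s$ does.

\subsection{Sets and codes}

We identify a code with the family $\calF$ of its supports. The \emph{trace} of $\calF$ on $J$ is $\{S\cap J:S\in\calF\}$. Taking traces does not increase $\NRD$ or $\CL$, and $\NRD(\calF)\le\CL(\calF)$. The \emph{union closure} $\calU(\calF)$ consists of all unions of members of $\calF$, including $\emptyset$. Adding such a union to $\calF$ does not change $\CL(\calF)$, since $\CL(\calF)$ is the number of steps in a longest strictly increasing chain in $\calU(\calF)$.

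The supports of a linear code of dimension $k$, over any field, have chain length at most $k$. Indeed, codewords witnessing a chain form a triangular system and are therefore linearly independent.

\subsection{VC dimension}

A family \emph{shatters} $J$ if its trace on $J$ is $2^J$. Its \emph{VC dimension} is the largest size of a shattered set.

\begin{lemma}[\cite{BG25}]\label{lem:vc}
The VC dimension of $\calU(\calF)$ is at most $\NRD(\calF)$.
\end{lemma}
\begin{proof}
Suppose $J$ is shattered. Each singleton of $J$ is the trace of a union, hence of one of the members of $\calF$ in that union. These members form a $|J|$-moonflower.
\end{proof}

The Sauer--Shelah lemma \cite{Sau72,She72} states that a family of more than $\sum_{j\le s}\binom mj$ subsets of $[m]$ shatters a set of size $s+1$. We need the following consequence, in the spirit of Elton's theorem \cite{Elt83}. It is used for both the upper and the lower bounds.

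\begin{lemma}[Shattering with a margin]\label{lem:margin}
Let $m\ge3$, $\gamma>0$ and $P\subseteq\R^m$. Suppose that for at least half of all $\tau\in\{\pm1\}^m$ there is $y\in P$ with $\tau_iy_i\ge\gamma$ for all but at most $m/20$ indices $i$. Then there is $J\subseteq[m]$ with $|J|\ge m/20$ such that
\[
\text{for every }z\in\R^J\text{ there is }y\in P\text{ with }\ \sum_{i\in J}z_iy_i\ge\gamma\|z\|_1 .
\]
\end{lemma}
\begin{proof}
Let $s=\lfloor m/20\rfloor$ and $N=\sum_{j\le s}\binom mj$. The entropy bound on binomial sums gives $N\le2^{0.29m}$. Some set $E$ with $|E|\le s$ is the set of exceptional indices for at least $2^{m-1}/N$ of the vectors $\tau$. The number of distinct restrictions of these vectors to $[m]\setminus E$ is at least
\[
2^{m-1-s}/N\ge2^{0.66m-1}>2^{0.29m}\ge N.
\]
So they take all sign patterns on some $J\subseteq[m]\setminus E$ of size $s+1$. Given $z$, pick such a $\tau$ with $\tau_iz_i=|z_i|$ on $J$, and take the corresponding $y$.
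\end{proof}

\subsection{Discrepancy}

For $\calA\subseteq2^{[m]}$, let $\pdisc(\calA)$ be the least $D$ with the following property: for every $J\subseteq[m]$ there is $\chi\in[-1,1]^J$ with $\|\chi\|_1\ge|J|/2$ and $|\chi(A\cap J)|\le D$ for all $A\in\calA$.

\begin{definition}[$d$-simple family]
A family $\calA$ is \emph{$d$-simple} if there are two families $\calA_1,\calA_2$ of VC dimension at most $d$ such that, for each $A\in\calA$, the vector $\one_A$ is a signed sum of at most three indicators of members of $\calA_1\cup\calA_2$.
\end{definition}

\begin{lemma}[Additive discrepancy]\label{lem:disc}
There is an absolute constant $C_0$ such that, for all $d\ge1$, every $d$-simple family on $m$ points satisfies $\pdisc(\calA)\le C_0\sqrt d\,m^{1/2-1/(2d)}$.
\end{lemma}

For fixed $d$ this is due to Matou\v{s}ek \cite{Mat95}. Since the dependence on $d$ matters here, Appendix \ref{sec:app} gives a proof.

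\section{Relative discrepancy}\label{sec:relative}

In this section we convert additive discrepancy into relative discrepancy. We work with arbitrary sets of nonnegative vectors, which costs nothing extra.

\subsection{Random unions}

\begin{definition}[Representation]
Let $V\subseteq\R^m_{\ge0}$ and $\theta>0$. A family $\calA\subseteq2^{[m]}$ \emph{$\theta$-represents} $V$ if there is a function $\phi:[0,\infty)\to[0,1]$ such that:
\begin{enumerate}
\item $\phi(s)-\phi(s')\ge\theta(s-s')$ whenever $0\le s'\le s\le1$;
\item for every finite nonnegative combination $u$ of vectors in $V$, there is a random set $A\in\calA$ with $\Pr[i\in A]=\phi(u_i)$ for all $i$.
\end{enumerate}
\end{definition}

\begin{lemma}[Unions represent a family]\label{lem:unions}
For every $\calF\subseteq2^{[m]}$, the family $\calU(\calF)$ $(1/e)$-represents $\{\one_S:S\in\calF\}$.
\end{lemma}
\begin{proof}
Take $\phi(s)=1-e^{-s}$. Given $u=\sum_S\lambda_S\one_S$, select each $S$ independently with probability $1-e^{-\lambda_S}$, and let $A$ be the union of the selected sets. Then $\Pr[i\notin A]=\prod_{S\ni i}e^{-\lambda_S}=e^{-u_i}$.
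\end{proof}

\subsection{From additive to relative error}

\begin{theorem}[Relative partial coloring]\label{thm:relative}
Let $m\ge3$. Suppose $V\subseteq\R^m_{\ge0}$ is $\theta$-represented by a family $\calA$ with $\pdisc(\calA)\le D$, where $D>0$. Let $a\in(0,1]^m$ and $\delta=4000D/(\theta m)$. Then the set
\[
K:=\Big\{x\in[-1,1]^m:\ \Big|\sum_ia_ix_ic_i\Big|\le\delta\|c\|_1\ \text{ for all }c\in V\Big\}
\]
contains a point with at least $m/80$ coordinates equal to $-1$. Moreover, if $V$ is finite, then with probability at least $1/2$ over a uniform $\tau\in\{\pm1\}^m$, for every maximizer $x$ of $\ip\tau x$ over $K$, either $x$ or $-x$ is such a point.
\end{theorem}

\begin{proof}
The points of $[-1,1]^m$ with at least $m/80$ coordinates equal to $-1$ form a compact set, and each constraint is closed. We may therefore assume that $V$ is finite, so that $K$ is a symmetric polytope. Call $\tau$ \emph{bad} if some maximizer $x$ has $|x_i|=1$ for at most $m/40$ indices. It suffices to show that fewer than half of all $\tau$ are bad.

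\medskip\noindent\textbf{Step 1: duality.} Fix a bad $\tau$ and such a maximizer $x$. By LP duality, $\tau$ is a nonnegative combination of the outer normals of the constraints that are tight at $x$. Hence
\begin{equation}\label{eq:dual}
\tau_i=a_i(u_i-v_i)+r_i\qquad(i\in[m]).
\end{equation}
Here $u$ is a nonnegative combination of vectors $c\in V$ with $\sum_ia_ix_ic_i=\delta\|c\|_1$, and $v$ is a nonnegative combination of vectors $c\in V$ with $\sum_ia_ix_ic_i=-\delta\|c\|_1$. The vector $r$ satisfies $r_ix_i\ge0$, and $r_i=0$ whenever $|x_i|<1$. Take the inner product of \eqref{eq:dual} with $x$. Since the vectors in $V$ are nonnegative, we get
\[
m\ \ge\ \ip\tau x\ \ge\ \delta(\|u\|_1+\|v\|_1).
\]
Put $t=\delta/40$. By Markov's inequality, $t(u_i+v_i)>1$ for at most $m/40$ indices. So for all but at most $m/20$ indices $i$,
\begin{equation}\label{eq:good}
tu_i,\ tv_i\in[0,1]\qquad\text{and}\qquad\tau_i(u_i-v_i)=1/a_i\ge1.
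\end{equation}

\noindent\textbf{Step 2: passing to $\calA$.} Let $Q$ be the convex hull of $\{\one_A:A\in\calA\}$, and let $P=Q-Q$. This set does not depend on $\tau$. Define $y_i=\phi(tu_i)-\phi(tv_i)$. By the second property of $\phi$, we have $y\in P$. By the first property, every index satisfying \eqref{eq:good} has $\tau_iy_i\ge\theta t=100D/m$.

\medskip\noindent\textbf{Step 3: counting.} Suppose at least half of all $\tau$ are bad. Apply Lemma \ref{lem:margin} with $\gamma=100D/m$ to obtain a set $J$ with $|J|\ge m/20$. Choose $\chi\in[-1,1]^J$ with $\|\chi\|_1\ge m/40$ and $|\chi(A\cap J)|\le D$ for all $A\in\calA$. Then $\sum_{i\in J}\chi_iy_i\le2D$ for every $y\in P$. But the lemma supplies $y\in P$ with $\sum_{i\in J}\chi_iy_i\ge\gamma m/40=2.5D$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:step}
There is an absolute constant $C_1$ such that the following holds. Suppose $V\subseteq\R^m_{\ge0}$ is $\theta$-represented by a $d$-simple family, and $m\ge M:=M(d,\eps)$. Then the conclusion of Theorem \ref{thm:relative} holds with $\delta=C_1\theta^{-1}\eps\sqrt{M/m}$.
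\end{corollary}
\begin{proof}
Note that $m\ge M\ge1/\eps>3$ and $M^{(d+1)/(2d)}\ge\sqrt d/\eps$. By Lemma \ref{lem:disc},
\[
\pdisc(\calA)/m\le C_0\sqrt d\,m^{-(d+1)/(2d)}\le C_0\eps(M/m)^{(d+1)/(2d)}\le C_0\eps\sqrt{M/m}.\qedhere
\]
\end{proof}

\section{Optimal sparsification}\label{sec:upper}

All three upper bounds use the same iteration. Sparsifiers of $(V,w)$ for $V\subseteq\R^n_{\ge0}$ are defined exactly as for codes.

\begin{lemma}[Iteration]\label{lem:iterate}
Let $V\subseteq\R^n_{\ge0}$, $w\in\R^n_{\ge0}$ and $B\ge1$. Suppose that for every $\eps$-sparsifier $\alpha$ of $(V,w)$ of size $m\ge B$ with $\supp(\alpha)\subseteq\supp(w)$, there is $x\in[-1,1]^{\supp(\alpha)}$ with at least $m/160$ coordinates equal to $-1$ and
\begin{equation}\label{eq:iterate}
\Big|\sum_i\alpha_ix_ic_i\Big|\le\eps\sqrt{B/m}\,\ip wc\qquad\text{for all }c\in V.
\end{equation}
Then $(V,w)$ has an $\eps$-sparsifier of size at most $10^6B$.
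\end{lemma}
\begin{proof}
Start from $\alpha=w$. While the size exceeds $10^6B$, replace each $\alpha_i$ by $\alpha_i(1+x_i)$. The weights stay nonnegative, and each step multiplies the size by at most $1-1/160$. After any number of steps, the accumulated error on $c$ is therefore at most
\[
10^{-3}\eps\,\ip wc\sum_{j\ge0}(1-1/160)^{j/2}\ \le\ 0.32\,\eps\,\ip wc.
\]
So $\alpha$ remains an $\eps$-sparsifier, and the hypothesis applies at every step.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\calF\subseteq2^{[n]}$ satisfy $\NRD(\calF)\le k$, and let $M=M(k,\eps)$. If $n\le M$, keep all coordinates; this suffices because then $n\le M\log(1+n/M)$. So assume $n>M$. We may also assume $[n]\in\calF$, since the full set lies in no moonflower with two or more sets.

\paragraph{Parameter choices.} Let $L=\lceil\log(n/M)\rceil+2$ and $B=CLM$, where $C\ge4$ is a large absolute constant. As $B=O(M\log(1+n/M))$, it is enough to verify the hypothesis of Lemma \ref{lem:iterate}. Let $\alpha$ be an $\eps$-sparsifier of size $m\ge B$.

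\paragraph{Weight classes.} Define
\[
J_0=\{i:0<\alpha_i\le1\},\qquad J_j=\{i:2^{j-1}<\alpha_i\le2^j\}\quad(1\le j<L).
\]
A coordinate of $\supp(\alpha)$ in none of these classes has weight above $2^{L-1}\ge2n/M$. Since $\alpha([n])\le2n$, there are at most $M\le m/4$ such coordinates. Call a class \emph{large} if it has at least $m/(4L)$ elements. The remaining classes contain at most $m/4$ coordinates in total, so the large classes contain at least $m/2$.

\paragraph{Coloring.} Let $J_j$ be large, so that $|J_j|\ge M$. By Lemmas \ref{lem:vc} and \ref{lem:unions}, the trace of $\calF$ on $J_j$ is $(1/e)$-represented by a $k$-simple family. Apply Corollary \ref{cor:step} with $a_i=\alpha_i/2^j$. We obtain values $x_i\in[-1,1]$ for $i\in J_j$, at least $|J_j|/80$ of them equal to $-1$, such that for all $S\in\calF$,
\[
\Big|\sum_{i\in S\cap J_j}\alpha_ix_i\Big|\le\delta\,2^j|S\cap J_j|,\qquad\text{where }\delta:=eC_1\eps\sqrt{4LM/m}.
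\]
Set $x_i=0$ outside the large classes. Then at least $m/160$ coordinates of $x$ equal $-1$.

\paragraph{Accuracy.} For $j\ge1$ we have $2^j|S\cap J_j|\le2\alpha(S\cap J_j)$, and for $j=0$ we have $|S\cap J_0|\le|S|$. Summing over the classes and using $\alpha(S)\le(1+\eps)|S|$,
\[
\Big|\sum_{i\in S}\alpha_ix_i\Big|\le\delta\big(|S|+2\alpha(S)\big)\le4\delta|S|.
\]
This is \eqref{eq:iterate} once $C\ge(8eC_1)^2$.

\paragraph{Algorithm.} Each coloring comes from a linear program with $O(|\calF|+n)$ constraints and a random objective, with $\delta$ rounded up to a rational number. It succeeds with probability at least $1/2$, and success can be checked. To keep the bit lengths small, round the weights down to multiples of $\eps/(2n)$ after each step. There are at most $n$ steps, so this adds an error of at most $\eps|S|/2$, which fits in the slack left in the proof of Lemma \ref{lem:iterate}. \qed

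\subsection{Weighted codes}

The following lemma lets us treat all weight scales at once. It yields $\ell-1$ rather than $\ell$, which is what makes the exponent in Theorem \ref{thm:cl} sharp.

\begin{lemma}[Intersections with prefixes]\label{lem:prefix}
Let $\ell\ge2$. Suppose $\calF\subseteq2^{[m]}$ covers $[m]$ and $\CL(\calF)\le\ell$. Let $\calF'=\{S\cap[h]:S\in\calF,\ h\in[m]\}$. Then $\calU(\calF')$ is $(\ell-1)$-simple.
\end{lemma}
\begin{proof}
Write $\bar S=[m]\setminus S$. Let $\calA_1$ be the family of prefixes $[h]$, which has VC dimension at most $1$. Let
\[
\calA_2=\{\bar S\setminus U:\ \emptyset\ne S\in\calF,\ U\in\calU(\calF')\}.
\]
Take a nonempty $U\in\calU(\calF')$, and let $h=\max U$. Some $S\in\calF$ containing $h$ satisfies $S\cap[h]\subseteq U\subseteq[h]$. Checking coordinates inside and outside $[h]$ separately gives
\[
\one_U=\one_{[h]}+\one_{\bar S\setminus[h]}-\one_{\bar S\setminus U}.
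\]
Since $\calF$ covers $[m]$, we have $[h]\in\calU(\calF')$. So the last two sets belong to $\calA_2$.

It remains to bound the VC dimension of $\calA_2$. Suppose it shatters $I=\{i_1<\cdots<i_r\}$. Some member of $\calA_2$ contains $I$, so there is a nonempty $S_0\in\calF$ disjoint from $I$. For each $j\in[r]$, there are $S\in\calF$ and $U\in\calU(\calF')$ with $(S\cup U)\cap I=\{i_j\}$. If $i_j\in S$, put $S_j=S$. Otherwise $i_j\in S'\cap[h]\subseteq U$ for some $S'\in\calF$ and $h\ge i_j$, and we put $S_j=S'$. In both cases $S_j$ contains $i_j$ and none of $i_1,\ldots,i_{j-1}$.

In the sequence $S_0,S_r,S_{r-1},\ldots,S_1$, each set therefore has an element outside all the earlier ones. Hence $r+1\le\ell$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:cl}]
Delete the coordinates that lie in no set. If $\ell=1$, all nonempty sets are equal and one coordinate suffices. Let $\ell\ge2$ and $M=M(\ell-1,\eps)\le\ell\eps^{-2+2/\ell}$. We verify the hypothesis of Lemma \ref{lem:iterate} with $B=CM$ for a large constant $C$.

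Let $\alpha$ be an $\eps$-sparsifier of size $m\ge B$. Label its support by $[m]$ so that $\alpha_1\ge\cdots\ge\alpha_m$, put $\alpha_{m+1}=0$, and pass to the trace on $[m]$. By Lemmas \ref{lem:unions} and \ref{lem:prefix}, we may apply Corollary \ref{cor:step} to $\calF'$ with $d=\ell-1$ and all $a_i=1$. This gives $x\in[-1,1]^m$ with at least $m/80$ coordinates equal to $-1$ and $|x(S\cap[h])|\le\delta|S\cap[h]|$ for all $S$ and $h$, where $\delta=eC_1\eps\sqrt{M/m}$. Summing by parts,
\[
\Big|\sum_{i\in S}\alpha_ix_i\Big|=\Big|\sum_{h=1}^m(\alpha_h-\alpha_{h+1})\,x(S\cap[h])\Big|\le\delta\sum_{h=1}^m(\alpha_h-\alpha_{h+1})|S\cap[h]|=\delta\,\alpha(S).
\]
As $\alpha(S)\le2w(S)$, this gives \eqref{eq:iterate}. The linear programs here depend on $\alpha$ only through the ordering of its entries. So their solutions have polynomial bit length, and the iteration runs in randomized polynomial time.
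\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:linear}]
Linear codes of dimension $k$ have chain length at most $k$. For a hypergraph, the coordinates are the hyperedges and the sets are the cuts. Given a sequence of bipartitions of the vertices, consider the common refinement of the first $j$ of them. If the next cut contains a hyperedge that was not cut before, this partition is strictly refined. That can happen at most $N-1$ times, so the chain length is at most $N-1$.
\end{proof}

\subsection{Real-valued codes}

Here stable random variables take the place of random unions. For $0<p<2$, let $Z$ be the symmetric $p$-stable variable with $\E e^{isZ}=e^{-|s|^p}$. Its density $f_p$ is positive and continuous, and $z^{1+p}f_p(z)$ has a positive limit as $z\to\infty$ \cite{Zol86}. For independent copies $Z_j$, the sum $\sum_js_jZ_j$ is distributed as $(\sum_j|s_j|^p)^{1/p}Z$.

\begin{proof}[Proof of Theorem \ref{thm:lp}]
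Let $V=\{(|\ip{g_i}\xi|^p)_i:\xi\in\R^d\}$, and let $\calA$ consist of the sets $\{i:|\ip{g_i}\xi|>1\}$ for $\xi\in\R^d$. Each such set is a disjoint union of two sets cut out by halfspaces. Halfspaces in $\R^d$ have VC dimension $d+1$, so $\calA$ is $(d+1)$-simple.

Put $\phi(s)=\Pr[s^{1/p}|Z|>1]$, a continuous function on $[0,\infty)$. For $s\in(0,1]$ we have $\phi'(s)=(2/p)z^{1+p}f_p(z)$ with $z=s^{-1/p}\ge1$. Hence $\phi'(s)\ge\theta_p$ for some $\theta_p>0$. A nonnegative combination $u$ of vectors in $V$ has the form $u_i=\sum_j|\ip{g_i}{\xi_j}|^p$. For the random point $\xi=\sum_jZ_j\xi_j$, we have $\Pr[|\ip{g_i}\xi|>1]=\phi(u_i)$. Thus $\calA$ $\theta_p$-represents $V$.

This holds for any list of vectors. Given a sparsifier $\alpha$, apply it to the vectors $\alpha_i^{1/p}g_i$ with $i\in\supp(\alpha)$. Corollary \ref{cor:step}, with all $a_i=1$, then gives \eqref{eq:iterate} with $B=O_p(M(d+1,\eps))=O_p(d/\eps^2)$.
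\end{proof}

\section{Lower bounds}\label{sec:lower}

\subsection{Rigid families}

\begin{definition}[Rigid family]
A family $\calG\subseteq2^J$ is \emph{$\kappa$-rigid} if $\emptyset,J\in\calG$ and $\max_{S\in\calG}|z(S)|\ge\kappa\|z\|_1$ for every $z\in\R^J$.
\end{definition}

Every trace of a $\kappa$-rigid family is $\kappa$-rigid, as one sees by extending $z$ by zeros. Let $\kappa_0=80^{-3}/16$.

\begin{lemma}[Existence of rigid families]\label{lem:rigid}
For every $d\ge1$ and $0<\kappa\le\kappa_0$, there is a $\kappa$-rigid family on $\Omega(M(d,\kappa))$ points with chain length at most $d+1$. For $d=1$ there is also a $\kappa$-rigid family on $\Omega(M(1,\kappa))$ points with non-redundancy $1$.
\end{lemma}

\begin{proof}
For $d=1$, let $b=\lfloor1/(2\kappa)\rfloor$. Take $\emptyset$ and $[b]$, together with either the complements of the singletons (chain length $2$) or the prefixes (non-redundancy $1$). In both cases each $z_i$ is a difference of two values $z(S)$. Hence $\max_S|z(S)|\ge\|z\|_1/(2b)\ge\kappa\|z\|_1$. From now on let $d\ge2$.

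\paragraph{Parameter choices.} Let $\rho=16\kappa$, and pick a prime $q$ with $20\rho^{-2/(d+1)}\le q\le40\rho^{-2/(d+1)}$. Set
\[
\sigma^2=\frac1q\Big(1-\frac1q\Big),\qquad\beta=\frac\rho{\sigma^2},\qquad m=\Big\lfloor\frac d{2q\rho^2}\Big\rfloor.
\]
Then $\beta\le2q\rho\le80\rho^{1/3}\le1$ and $m\beta^2\sigma^2\le d$. Also $m\ge3$ and $m=\Omega(M(d,\kappa))$.

\paragraph{A random linear code.} Choose $g_1,\ldots,g_m\in\F_q^{d+1}$ and $\tau\in\{\pm1\}^m$ uniformly and independently. Let $\Lambda$ contain one representative of each class of proportional nonzero linear forms on $\F_q^{d+1}$, so $|\Lambda|\ge q^d$. For $f\in\Lambda$ put
\[
S_f=\{i:f(g_i)\ne0\},\qquad\psi_f=(1-1/q)\one_{[m]}-\one_{S_f}.
\]
Each entry $\psi_f(i)$ lies in $[-1,1]$ and has mean $0$ and variance $\sigma^2$. For $f\ne f'$, the entries $\psi_f(i)$ and $\psi_{f'}(i)$ are independent. Define the Riesz products $\mu_f$ and the vector $y$ by
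\[
\mu_f=\prod_{j=1}^m\big(1+\beta\tau_j\psi_f(j)\big)\ge0,\qquad y=\frac1{|\Lambda|}\sum_{f\in\Lambda}\mu_f\psi_f.
\]

\paragraph{Moments.} By independence across coordinates, $\E\mu_f=1$ and $\E[\tau_iy_i]=\beta\sigma^2=\rho$. Averaging over $\tau$ first, we get
\[
\E\big[\mu_f\mu_{f'}\psi_f(i)\psi_{f'}(i)\big]=\E\Big[\psi_f(i)\psi_{f'}(i)\prod_{j=1}^m\big(1+\beta^2\psi_f(j)\psi_{f'}(j)\big)\Big].
\]
For $f\ne f'$ this equals $\beta^2\sigma^4=\rho^2$. For $f=f'$ it is at most $2\sigma^2(1+\beta^2\sigma^2)^{m-1}\le2e^d/q$. Therefore
\[
\E(y_i-\rho\tau_i)^2=\E y_i^2-\rho^2\le\frac{2e^d}{q^{d+1}}\le\frac{2e^d}{20^{d+1}}\,\rho^2\le\frac{\rho^2}{320},
\]
and so $\Pr[\tau_iy_i<\rho/2]\le1/80$. Now apply Markov's inequality twice. With probability at least $1/2$, we have both $|\Lambda|^{-1}\sum_f\mu_f\le4$ and $\tau_iy_i\ge\rho/2$ for all but at most $m/20$ indices. Fix $g_1,\ldots,g_m$ for which this holds for at least half of all $\tau$.

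\paragraph{Extracting the family.} Apply Lemma \ref{lem:margin} with $\gamma=\rho/2$ and
\[
P=\Big\{\sum_f\nu_f\psi_f:\ \nu_f\ge0,\ \sum_f\nu_f\le4\Big\}.
\]
Let $J$ be the resulting set, so $|J|\ge m/20$, and let $\calG=\{S_f\cap J:f\in\Lambda\}\cup\{\emptyset,J\}$. For $z\in\R^J$,
\[
\frac\rho2\|z\|_1\le4\max_f\Big|\sum_{i\in J}z_i\psi_f(i)\Big|\le8\max_{S\in\calG}|z(S)|.
\]
Thus $\calG$ is $\kappa$-rigid.

Finally, $g_i\ne0$ for all $i\in J$. Otherwise every vector in $P$ would be nonnegative at $i$, and the conclusion of Lemma \ref{lem:margin} would fail for the vector $z=-\one_{\{i\}}$. So $J$ is a union of the sets $S_f\cap J$. These are supports in a linear code of dimension at most $d+1$, which gives $\CL(\calG)\le d+1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:cl}]
If $\ell=1$ or $\eps>\kappa_0/2$, take $\ell$ disjoint singletons, all of which must be kept. Otherwise take a $2\eps$-rigid family on $b=\Omega(M(\ell-1,\eps))$ points with chain length at most $\ell$. If $\alpha$ is an $\eps$-sparsifier, then $z=\alpha-\one$ satisfies $2\eps\|z\|_1\le\eps b$. Each omitted coordinate contributes $1$ to $\|z\|_1$, so at least $b/2$ coordinates are kept.
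\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

First suppose $\eps>\kappa_0/6$, so that $M=\Theta(k)$. Here the disjoint chains used in \cite{LMW26} suffice. Take $b=\min(k,n)$ chains on disjoint ground sets, each with sets of sizes $1,2,4,\ldots,2^{\lfloor\log(n/b)\rfloor}$. This family has non-redundancy $b$. Since $1+\eps<2(1-\eps)$, a sparsifier needs a new coordinate for every set. Its size is therefore $\Omega(k\log(1+n/k))$.

Now let $\eps\le\kappa_0/6$. By Lemma \ref{lem:rigid}, after taking a trace if necessary, there is a $6\eps$-rigid family $\calG$ on $b$ points, where $b\le n$ and either $b=n$ or $b=\Omega(M)$. It has $\NRD(\calG)\le k+1$, and for $k=1$ we may take $\NRD(\calG)=1$.

\paragraph{Construction.} Let $L=\lfloor\log(1+n/b)\rfloor\ge1$. For $j=0,\ldots,L-1$, \emph{level} $j$ consists of $2^j$ copies of each of the $b$ points. This uses $b(2^L-1)\le n$ coordinates, and any remaining coordinates lie in no set. Let $W_j$ be the union of the levels below $j$, so $|W_j|<2^jb$. For $S\in\calG$, let $S^{(j)}$ be the set of all level-$j$ copies of points of $S$. Define
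\[
\calF=\{W_j\cup S^{(j)}:\ 0\le j<L,\ S\in\calG\}.
\]
Two sets with different values of $j$ are nested, so they cannot lie in a common moonflower. Hence $\NRD(\calF)=\NRD(\calG)$.

\paragraph{Size bound.} Let $\alpha$ be an $\eps$-sparsifier of $\calF$, and fix $j$. Define $z\in\R^b$ by $z_i=2^{-j}\alpha(\{i\}^{(j)})-1$. For $S\in\calG$, the number $2^jz(S)$ is the error of $\alpha$ on $W_j\cup S^{(j)}$ minus its error on $W_j$. Both sets belong to $\calF$, and they have sizes at most $2^{j+1}b$ and $2^jb$. So $|z(S)|\le3\eps b$ for all $S\in\calG$, and rigidity gives $\|z\|_1\le b/2$.

If no level-$j$ copy of $i$ is kept, then $z_i=-1$. Hence $\alpha$ keeps at least $b/2$ coordinates on each level. Its size is at least
\[
\frac{bL}2\ \ge\ \frac b4\log\Big(1+\frac nb\Big)\ =\ \Omega\Big(M\log\Big(1+\frac nM\Big)\Big).\tag*{\qed}
\]

\noindent\textbf{Remark.} It is also asked in \cite{LMW26} what happens for roughly balanced codes. Let $\eps\le\kappa_0/6$, and take a $6\eps$-rigid family on $b=\Omega(M)$ points from Lemma \ref{lem:rigid}. Add $b$ coordinates that lie in every set and $b$ that lie in none. The non-redundancy is unchanged, and all codewords have relative weight in $[1/3,2/3]$. The calculation above shows that $b/2=\Omega(M)$ coordinates are still needed.

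\appendix

\section{Proof of Lemma \ref{lem:disc}}\label{sec:app}

We follow the chaining argument of \cite{Mat95}, keeping track of $d$. It relies on two published results.

\begin{theorem}[Packing bound \cite{Hau95}]\label{thm:haussler}
Let $d\ge1$ and $\rho\in(0,1]$. Suppose a family on $N$ points has VC dimension at most $d$, and any two of its members differ in at least $\rho N$ points. Then it has at most $e(d+1)(2e/\rho)^d\le(32/\rho)^d$ members.
\end{theorem}

\begin{theorem}[Partial coloring \cite{LM15}]\label{thm:lm}
Let $v_1,\ldots,v_s\in\R^N$, and let $\lambda_1,\ldots,\lambda_s\ge0$ satisfy $\sum_je^{-\lambda_j^2/16}\le N/16$. Then there is $\chi\in[-1,1]^N$ with at least $N/2$ coordinates equal to $\pm1$ and $|\ip{v_j}\chi|\le\lambda_j\|v_j\|_2$ for all $j$.
\end{theorem}

In \cite{LM15} the coordinates are obtained within an arbitrarily small distance of $\pm1$. The form above follows by compactness.

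\begin{proof}[Proof of Lemma \ref{lem:disc}]
Fix $J\subseteq[m]$ with $N=|J|\ge1$, and let $\calB$ be the trace of $\calA_1\cup\calA_2$ on $J$. Since $N\le m$ and each $\one_A$ is a signed sum of at most three indicators, it suffices to find $\chi\in[-1,1]^J$ with $\|\chi\|_1\ge N/2$ and $|\chi(B)|=O(\sqrt{dN^{1-1/d}})$ for all $B\in\calB$.

Let $\rho_j=2^{11-j}N^{-1/d}$ for $j\ge0$. If $\rho_j>1$, put $\calN_j=\{\emptyset\}$. Otherwise let $\calN_j$ be a maximal subfamily of $\calB$ whose members pairwise differ in at least $\rho_jN$ points. In the latter case, Theorem \ref{thm:haussler} applied to $\calA_1$ and to $\calA_2$ gives
\[
|\calN_j|\le2(32/\rho_j)^d\le(64/\rho_j)^d\le2^{jd}N/32.
\]
Stop at the first $j$ with $\rho_jN\le1$, where $\calN_j=\calB$. For $j\ge1$, each $B\in\calN_j$ has a parent $\pi_j(B)\in\calN_{j-1}$ that differs from it in at most $\rho_{j-1}N$ points.

Apply Theorem \ref{thm:lm} to the vectors $\one_B$ for $B\in\calN_0$, with threshold $0$, and to the vectors $\one_B-\one_{\pi_j(B)}$ for $B\in\calN_j$ and $j\ge1$, with threshold $4\sqrt{2jd}$. Levels with $\rho_j>1$ contribute only the zero vector and are left out. The hypothesis holds because
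\[
\frac N{32}\Big(1+\sum_{j\ge1}2^{jd}e^{-2jd}\Big)\le\frac N{16}.
\]
The resulting $\chi$ has $\|\chi\|_1\ge N/2$. Following parents from any $B\in\calB$ down to level $0$ gives
\[
|\chi(B)|\le\sum_{j\ge1}4\sqrt{2jd\,\rho_{j-1}N}=O\big(\sqrt{dN^{1-1/d}}\big).\qedhere
\]
\end{proof}

\end{document}
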